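\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\fpb}{\overline{\bf F}_p}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{On the heights of annihilators of unramified Iwasawa modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
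\maketitle

\begin{abstract}
Let $p$ be a prime and $F$ a number field containing $\mu_{2p}$. For a finite extension $E$ of $F$ inside its maximal pro-$p$ extension unramified outside $p$, we consider the unramified Iwasawa module over the compositum of the $\zp$-extensions of $E$. Greenberg conjectured that its annihilator has height at least $2$. We prove, with no further hypothesis, that this height tends to infinity with $E$. If $F$ is abelian, for instance $\Q(\mu_p)$ for an arbitrary odd prime, then the height is at least a constant multiple of the degree all the way up the cyclotomic tower of any sufficiently large $E$. The proof rests on an unconditional lower bound for the ranks of cup product pairings. We also obtain free pro-$p$ extensions of arbitrarily large rank in which the $p$-class group of the ring of $p$-integers does not change.
\end{abstract}

\section{Introduction}

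Fix a prime $p$. For an algebraic extension $L$ of $\Q$, write $X_L$ for the Galois group over $L$ of its maximal unramified abelian pro-$p$ extension, and $Y_L$ for the quotient of $X_L$ by the decomposition groups above $p$. When $L$ is a number field, these are the $p$-parts of the class groups of its ring of integers and of its ring of $p$-integers.

For a number field $E$, let $\tilde{E}$ be the compositum of its $\zp$-extensions, and put $\Gamma_E = \Gal(\tilde{E}/E)$. Then $X_{\tilde{E}}$ is a finitely generated torsion module over the power series ring $\zp[[\Gamma_E]]$. We write $\hgt(E)$ for the height of its annihilator, with $\hgt(E) = \infty$ if the module is zero. The following is \cite[Conjecture 3.5]{greenberg}.

\begin{conjecture}[Greenberg] \label{conj}
One has $\hgt(E) \ge 2$.
\end{conjecture}

The published cases of the conjecture depend on hypotheses on class groups and units, or on computation. We mention the work of Minardi \cite{minardi} on imaginary quadratic fields, of Fujii \cite{fujii,fujii2} and Yanagisawa \cite{yanagisawa} on CM fields, and of McCallum \cite{mccallum} and McCallum and Sharifi \cite{mcs} on $\Q(\mu_p)$.

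Sharifi \cite{sharifi} found that the height can be much larger than $2$. Under Vandiver's conjecture, he showed that
$$
\hgt(\Q(\mu_p)) \ge 1 + \frac{s}{r^2-r+1},
$$
where $r$ is the index of irregularity and $s$ counts certain cyclotomic units with nonzero cup products. For $p < 1000$, computations show that $s$ is close to $(p-1)/2$. This raises two questions.

\begin{enumerate}
\item[1.] Are large heights a general feature of number fields of large degree?
\item[2.] Can the nonvanishing of cup products that produces them be proved for all $p$?
\end{enumerate}

We answer both positively for every number field, after a finite extension unramified outside $p$ and $\infty$. Let $F$ be any number field containing $\mu_{2p}$, and let $\Omega$ be its maximal pro-$p$ extension unramified outside $p$. By a \emph{layer} we mean a finite extension of $F$ in $\Omega$. A statement holds for \emph{sufficiently large} layers if it holds for all layers containing some fixed one, and limits over layers are taken in this sense. For a layer $E$, set
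$$
n_E = [E:\Q], \qquad G_E = \Gal(\Omega/E), \qquad w_E = \dim H^2(G_E,\fp).
$$
The number $w_E+1$ is the $p$-rank of $Y_E$ plus the number of primes of $E$ above $p$.

\begin{theorem} \label{main}
For every $c$, one has $\hgt(E) \ge c$ for all sufficiently large layers $E$. More precisely, there is a $\delta > 0$ such that
$$
\hgt(E) \ge \delta\, \frac{n_E}{w_E+1}
$$
for all sufficiently large layers $E$ that are Galois over $F$, and the right-hand side tends to infinity.
\end{theorem}

Conjecture \ref{conj} for these fields is the case $c = 2$. A finite value of $\hgt(E)$ cannot exceed the dimension of $\zp[[\Gamma_E]]$, which is at most $n_E+1$. In cyclotomic towers, our lower bound has this order of magnitude.

\begin{theorem} \label{cyclotomic}
Suppose that $F$ is abelian over $\Q$, for example that $F = \Q(\mu_p)$ for any odd prime $p$. For every sufficiently large layer $E$, there is a $\delta_E > 0$ such that
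$$
\hgt(E(\mu_{p^n})) \ge \delta_E\, [E(\mu_{p^n}):\Q] \quad \text{for all } n \ge 0.
$$
\end{theorem}

Neither Vandiver's conjecture nor Leopoldt's is assumed, and Theorem \ref{main} does not assume the vanishing of a $\mu$-invariant. On the other hand, our method requires the enlargement of $F$. We do not prove Conjecture \ref{conj} for $F$ itself, and we give no bound on the size of the enlargement.

Both theorems come from the following result. It is a quantitative counterpart, for large layers, of the surjectivity that McCallum and Sharifi conjectured for $\Q(\mu_p)$ in \cite[Conjecture 5.3]{mcs}.

\begin{theorem} \label{cup}
There is an $\epsilon > 0$ with the following property. Let $E$ be a sufficiently large layer, Galois over $F$, and let $\phi \colon H^2(G_E,\fp) \to \fpb$ be a nonzero homomorphism. Then the bilinear form $\phi(a \cup b)$ on $H^1(G_E,\fp) \otimes \fpb$ has rank at least $\epsilon n_E/w_E$. If $\phi$ is fixed by $\Gal(E/F)$, its rank is at least $\epsilon n_E$. In particular, cup products span $H^2(G_E,\fp)$.
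\end{theorem}

For a regular prime $p$, the $p$-class group stays trivial in all $p$-extensions of $\Q(\mu_p)$ unramified outside $p$. Theorem \ref{cup} shows that every number field behaves similarly on a large part of its tower.

\begin{theorem} \label{free}
For every $c$, there are a layer $E$ and a Galois extension $L$ of $E$ in $\Omega$ with the following properties. The group $\Gal(L/E)$ is free pro-$p$ of rank $c$, each prime of $E$ above $p$ has a unique extension to $L$, and the norm $Y_{E'} \to Y_E$ is an isomorphism for every layer $E'$ between $E$ and $L$.
\end{theorem}

Here is the plan of the proof. After passing to a class field, a linear form on $H^2$ becomes a weighted sum of local invariants. We bound the rank of the resulting pairing by means of the $p$-adic rank of units at a set of primes above $p$, and we estimate the latter with the transcendence theorem of Waldschmidt and Masser. The passage from characteristic $0$ to characteristic $p$ uses a determinant of the kind found in proofs of the principal ideal theorem, a theorem which McCallum \cite{mccallum} applied to Conjecture \ref{conj}. Each enlargement of the field creates new linear forms. We control these with a fixed point argument of Koll\'ar and Szab\'o.

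\section{Cup products and the growth of Iwasawa modules} \label{growth}

We fix an isomorphism $\mu_p \cong \fp$. For a layer $E$, let $S_E$ be its set of primes above $p$, let $g_E = |S_E|$, and write $H^i(E) = H^i(G_E,\fp)$. We use the following standard facts \cite[(8.3.11), (8.3.18), (8.6.10), (10.4.8)]{nsw}.

\begin{enumerate}
\item[(A)] The group $G_E$ has cohomological dimension at most $2$.
\item[(B)] The local invariants give an exact sequence, compatible with corestriction,
$$
0 \to Y_E \to H^2(G_E,\zp(1)) \to \bigoplus_{v \in S_E} \zp \to \zp \to 0.
$$
Its reduction modulo $p$ is exact and describes $H^2(E)$. Thus $w_E = \dim Y_E/p + g_E - 1$.
\item[(C)] The image $\mc{L}_E$ of $H^1(E) \to \bigoplus_{v \in S_E} H^1(E_v,\fp)$ is its own orthogonal complement under the sum of the local cup products. The kernel of this map is dual to $Y_E/p$. Since $H^1(E_v,\fp)$ has dimension $[E_v:\Q_p]+2$, we have $\dim H^1(E) = n_E/2+1+w_E$.
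\end{enumerate}

Let $d_E$ be the $\zp$-rank of $\Gamma_E$. Class field theory gives $d_E \ge n_E/2+1$, so
$$
V_E = \Hom(\Gamma_E,\fp)
$$
has codimension at most $w_E$ in $H^1(E)$.

For $F \subseteq L \subseteq \Omega$, let $M_L$ be the inverse limit under corestriction of $H^2(E)$ over the layers $E$ in $L$. If $L$ is Galois over a layer $E$ with group $Q$, then $M_L = H^2(G_E,\fp[[Q]])$ by Shapiro's lemma. By (A), the functor $H^2(G_E,\,\cdot\,)$ is right exact. Hence
\begin{equation} \label{descent}
(M_L)_N \cong M_{L^N}
\end{equation}
for closed normal subgroups $N$ of $Q$, and $M_L$ is finitely generated over $\fp[[Q]]$. Any extension of layers $E'/E$ is a tower of cyclic extensions, so corestriction is surjective on $H^2$, and
\begin{equation} \label{wmono}
w_{E'}/n_{E'} \le w_E/n_E.
\end{equation}

We call $L$ \emph{thin} if $M_L$ is finite, or equivalently if $w_E$ is bounded on the layers in $L$. A thin field has finitely many primes above $p$. By \eqref{wmono}, its finite extensions in $\Omega$ are thin.

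\begin{proposition} \label{thinheight}
Let $L$ be a thin $\zp^c$-extension of a layer $E$.
\begin{enumerate}
\item[a.] If $L'$ is a $p$-adic Lie extension of $E$ with $L \subseteq L' \subseteq \Omega$, then $X_{L'}$ is finitely generated over $\zp[[\Gal(L'/L)]]$.
\item[b.] We have $\hgt(E') \ge c$ for every layer $E'$ containing $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N = \Gal(L'/L)$. By \eqref{descent} and Nakayama's lemma, $M_{L'}$ is finitely generated over the noetherian ring $\fp[[N]]$. It contains $Y_{L'}/p$ by (B), so $Y_{L'}$ is finitely generated over $\zp[[N]]$. The kernel of $X_{L'} \to Y_{L'}$ is generated over $\zp[[N]]$ by one Frobenius element for each prime of $L$ above $p$. This proves part a.

For part b, replace $L/E$ by $LE'/E'$ and take $L' = \tilde{E}'$. By part a, the support of $X_{\tilde{E}'}$ has dimension at most $1+d_{E'}-c$, in a regular local ring of dimension $1+d_{E'}$.
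\end{proof}

\begin{lemma} \label{parameters}
Let $c \le d_E$. If $M_{\tilde{E}}$ has Krull dimension at most $d_E-c$ over $\fp[[\Gamma_E]]$, then $E$ has a thin $\zp^c$-extension.
\end{lemma}

\begin{proof}
Suppose that $L/E$ has group $\Gamma \cong \zp^j$ with $j > c$, and that $\dim M_L \le j-c$. For a nonmaximal prime $\mf{p}$ of $\fp[[\Gamma]]$, the elements $\gamma$ with $\gamma-1 \in \mf{p}$ form a proper closed subgroup of $\Gamma$ with torsion-free quotient. Such a subgroup has measure zero. We can therefore find $\gamma \notin \Gamma^p$ such that $\gamma-1$ lies in no nonmaximal minimal prime of the support of $M_L$. The fixed field $L_1$ of $\gamma$ is a $\zp^{j-1}$-extension of $E$, and $\dim M_{L_1} \le j-1-c$ by \eqref{descent}. Start with $\tilde{E}$ and repeat until $j = c$.
\end{proof}

Set $W_E = \Hom(H^2(E),\fpb)$. The next lemma is a version of the link between cup products and augmentation filtrations used in \cite{sharifi}; see also \cite{llsww}.

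\begin{lemma} \label{firstorder}
Let $a_1, \ldots, a_c \in V_E \otimes \fpb$ be linearly independent, and let $e$ be the dimension of the kernel of the map
$$
W_E^c \to \Hom(H^1(E),\fpb), \qquad (\phi_i) \mapsto \sum_{i=1}^c \phi_i(a_i \cup \,\cdot\,).
$$
\begin{enumerate}
\item[a.] If $e = 0$, then $E$ has a thin $\zp^c$-extension.
\item[b.] If $c = 1$, then the rank of $M_{\tilde{E}}$ over $\fp[[\Gamma_E]]$ is at most $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be a finite field over which the $a_i$ are defined, and let $\mf{m}$ be the maximal ideal of $R = \kappa[[t_1,\ldots,t_c]]$. Choose a surjection $\kappa[[\Gamma_E]] \to R$ that sends each $\gamma$ to $1+\sum_i a_i(\gamma)t_i$ modulo $\mf{m}^2$. Put $M = M_{\tilde{E}} \otimes_{\fp[[\Gamma_E]]} R$. By right exactness, $M/\mf{m}^jM = H^2(G_E,R/\mf{m}^j)$. The sequence $0 \to \mf{m}/\mf{m}^2 \to R/\mf{m}^2 \to \kappa \to 0$ thus identifies $\mf{m}M/\mf{m}^2M$ with the cokernel of the connecting map
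$$
H^1(G_E,\kappa) \to H^2(G_E,\kappa)^c, \qquad b \mapsto \pm(a_i \cup b)_i.
$$
By duality, this cokernel has dimension $e$.

If $e = 0$, then $\mf{m}M = 0$, so $M$ is finite. The kernel of $\kappa[[\Gamma_E]] \to R$ is generated by $d_E-c$ elements, so Lemma \ref{parameters} applies. If $c = 1$, the rank of $M_{\tilde{E}}$ is at most the $R$-rank of $M$, which is at most $\dim \mf{m}M/\mf{m}^2M$.
\end{proof}

\section{Class groups in unramified towers}

We next show that $w_E$ is negligible in comparison with $n_E$. We begin with two algebraic statements, both of which are used again in Section \ref{ranks}.

Let $P$ be a finite $p$-group and $\kappa$ a field of characteristic $p$. Let $Z$ be a left exact linear functor from finite-dimensional $\kappa[P]$-modules to finite-dimensional vector spaces. For a nonzero module $B$, the tensor product $\kappa[P] \otimes B$ is free of rank $\dim B$, and it has a filtration with $|P|$ graded pieces isomorphic to $B$. Therefore
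\begin{equation} \label{average}
\frac{\dim Z(\kappa[P])}{|P|} \le \frac{\dim Z(B)}{\dim B}.
\end{equation}

\begin{lemma} \label{fox}
Let $\mc{F}$ be a free pro-$p$ group of rank $N$, and let $\pi \colon \mc{F} \to \zp^m$ be a surjection. Let $r_1, \ldots, r_m \in \mc{F}$ satisfy $\pi(r_k) = q_k{\bf e}_k$, where the ${\bf e}_k$ are the standard basis vectors and the $q_k$ are powers of $p$. Put $q = \max_k q_k$. There are a finite field $\kappa$ and a character
$$
\chi \colon \zp^m \to 1+t\kappa[[t]], \qquad \chi(q_k{\bf e}_k) \equiv 1 \bmod t^q \ \text{ for all } k,
$$
with the following property. For $j \ge 1$, let $\mc{F}$ act on $B_j = \kappa[t]/(t^j)$ through $\chi \circ \pi$. Then the continuous crossed homomorphisms $\mc{F} \to B_j$ that vanish on $r_1, \ldots, r_m$ form a space of dimension at most
$$
(N-m)j + q\sum_{k=1}^m \Bigl(1-\frac{1}{q_k}\Bigr).
$$
\end{lemma}

\begin{proof}
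Choose a basis $x_1, \ldots, x_N$ of $\mc{F}$ with $\pi(x_l) = {\bf e}_l$ for $l \le m$ and $\pi(x_l) = 0$ for $l > m$. Write $R = \fp[[\zp^m]] = \fp[[t_1,\ldots,t_m]]$, with ${\bf e}_l$ corresponding to $1+t_l$. Let $\partial_l \colon \mc{F} \to R$ be the Fox derivative, that is, the crossed homomorphism taking $x_l$ to $1$ and the other basis elements to $0$. Put $J = (\partial_l r_k)_{1 \le k,l \le m}$. Evaluating the coboundary of $1 \in R$ at $r_k$ gives
$$
\sum_{l=1}^m J_{kl}\,t_l = t_k^{q_k}.
$$
The diagonal matrix with entries $t_k^{q_k-1}$ satisfies the same equations. Both matrices define maps from the Koszul complex on $(t_k^{q_k})_k$ to the Koszul resolution of $\fp$ on $(t_k)_k$. These maps agree in degree $0$, so they are homotopic. In degree $m$, this says that
$$
\det J \equiv \prod_{k=1}^m t_k^{q_k-1} \pmod{(t_1^{q_1},\ldots,t_m^{q_m})}.
$$

Now substitute $t_k = c_kt^{q/q_k}$, and put $s = q\sum_k(1-1/q_k)$. By the congruence, the coefficient of $t^s$ in $\det J$ is a nonzero polynomial in $c_1, \ldots, c_m$. Choose the $c_k$ in a finite field $\kappa$ so that it does not vanish, and set $\chi({\bf e}_k) = 1+c_kt^{q/q_k}$. Then $\det \chi(J)$ has order at most $s$ in $t$. By the theory of elementary divisors, the kernel of $\chi(J)$ on $B_j^m$ has dimension at most $s$.

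A crossed homomorphism $z \colon \mc{F} \to B_j$ is determined by the values $z(x_l)$, and $z(r_k) = \sum_l \chi(\partial_l r_k)z(x_l)$. Requiring that $z(x_l) = 0$ for $l > m$ imposes $(N-m)j$ linear conditions. The remaining $z$ that vanish on all $r_k$ form the kernel of $\chi(J)$.
\end{proof}

\begin{proposition} \label{sublinear}
We have $\lim_E w_E/n_E = 0$.
\end{proposition}

\begin{proof}
Let $E$ be a layer with $Y_E \cong \prod_{k=1}^m \Z/q_k\Z$, where $m \ge 1$ and all $q_k > 1$. Let $H$ be the class field of $Y_E$, and let $m'$ be the $p$-rank of $Y_H$. Let $Q$ be the Galois group of the maximal unramified pro-$p$ extension of $E$ in which the primes above $p$ split completely. Then $Q^{\rm ab} = Y_E$, so $Q$ is a quotient of a free pro-$p$ group of rank $m$ by a subgroup that contains elements $r_k$ as in Lemma \ref{fox}. The module $B_q$ of that lemma is a $Y_E$-module, and
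$$
\dim Z^1(Q,B_q) \le q\sum_k (1-1/q_k).
$$
Shapiro's lemma gives $\dim Z^1(Q,\kappa[Y_E]) = m'+|Y_E|-1$. By \eqref{average} and the inequality of the arithmetic and geometric means,
\begin{equation} \label{drop}
\frac{m'-1}{n_H} \le \frac{m-1}{n_E} - \frac{1}{n_E}\sum_{k=1}^m \frac{1}{q_k} \le \frac{m-1}{n_E} - \frac{m}{n_E}\,|Y_E|^{-1/m}.
\end{equation}

Fix $\epsilon > 0$. Choose a layer $E_0$ of the cyclotomic tower with $g_{E_0} \le \epsilon n_{E_0}$, and let $E_{i+1}$ be the class field of $Y_{E_i}$. The ratio $g_{E_i}/n_{E_i}$ and the root discriminant of $E_i$ are independent of $i$. By Minkowski's theorem, the class number of a field of degree $n$ and discriminant $\Delta$ is at most the number of its ideals of norm at most $|\Delta|^{1/2}$, hence at most $|\Delta|\zeta(2)^n$. Thus $\log|Y_{E_i}| \le Cn_{E_i}$ for a constant $C$.

Let $m_i$ be the $p$-rank of $Y_{E_i}$. If $m_i \ge \epsilon n_{E_i}$ for all $i$, then by \eqref{drop} the nonnegative numbers $(m_i-1)/n_{E_i}$ decrease by at least $\epsilon\exp(-C/\epsilon)$ at each step. This is impossible, so $w_{E_i} \le 2\epsilon n_{E_i}$ for some $i$. By \eqref{wmono}, the same holds for all larger layers.
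\end{proof}

For $m = 2$, the first inequality in \eqref{drop} goes back to Blackburn \cite{blackburn}. The use of the discriminant to bound the average size of the $q_k$ in a tower is due to Hajir and Maire \cite{hm}.

\section{Units at a set of primes above $p$}

Let $\mc{S} = \varprojlim S_E$ be the profinite set of primes of $\Omega$ above $p$. By a \emph{block} we mean an open and closed subset $\Sigma$ of $\mc{S}$ other than $\emptyset$ and $\mc{S}$. It is \emph{defined over} $E$ if it is the inverse image of a subset $\Sigma_E$ of $S_E$. Its \emph{density}
$$
\alpha = \frac{1}{n_E}\sum_{v \in \Sigma_E} [E_v:\Q_p]
$$
does not depend on $E$ and lies strictly between $0$ and $1$. Let $u_E(\Sigma)$ be the $\zp$-rank of the closure of $\mc{O}_E^{\times}$ in $\prod_{v \in \Sigma_E} \mc{O}_{E_v}^{\times}$.

We bound this rank using the $p$-adic theorem of Waldschmidt and Masser \cite{waldschmidt,masser}. An exposition with proof is given in \cite{dasgupta}.

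\begin{theorem}[Waldschmidt--Masser] \label{wm}
Let $A$ and $U$ be $\Q$-vector spaces of dimensions $d, l \ge 1$. Let $A \times U \to \C_p$ be a bilinear map whose values are $p$-adic logarithms of algebraic numbers. If its matrix has rank less than $dl/(d+l)$, then there are mutually orthogonal subspaces of $A$ and $U$ whose dimensions $d'$ and $l'$ satisfy $d'/d+l'/l > 1$.
\end{theorem}

For such a pairing and a subspace $A' \subseteq A$, let $l(A')$ be the codimension in $U$ of the orthogonal space $A'^{\perp}$.

\begin{corollary} \label{slopes}
Let $\theta > 0$ and $\eta \ge 0$. If $l(A') \ge \theta\dim A' - \eta$ for every $A'$, then the matrix of the pairing has rank at least $(\theta d-\eta)/(1+\theta)$.
\end{corollary}

\begin{proof}
Construct a chain $0 = A_0 \subsetneq A_1 \subsetneq \cdots \subsetneq A_s = A$ by choosing each $A_i$ in turn to minimize $l_i/d_i$, where $l_i = l(A_i)-l(A_{i-1})$ and $d_i = \dim A_i/A_{i-1}$. The ratios $l_i/d_i$ are then nondecreasing. By minimality and Theorem \ref{wm}, the induced pairing of $A_i/A_{i-1}$ with $A_{i-1}^{\perp}/A_i^{\perp}$ has rank at least
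$$
\frac{d_il_i}{d_i+l_i} \ge \frac{\min(l_i,\theta d_i)}{1+\theta}.
$$
These pairings are the diagonal blocks of a block triangular matrix for the original one. For a suitable $j$, we have
$$
\sum_i \min(l_i,\theta d_i) = l(A_j)+\theta(d-\dim A_j) \ge \theta d-\eta,
$$
which gives the result.
\end{proof}

\begin{proposition} \label{units}
For a block $\Sigma$ of density $\alpha$, we have
$$
\liminf_E \frac{u_E(\Sigma)}{n_E} \ge \frac{\alpha}{1+2\alpha}.
$$
\end{proposition}

\begin{proof}
Embed $\overline{\Q}$ in $\C$ and in $\C_p$, and let $\iota$ be complex conjugation. Fix $j$, and let $E$ be any layer that contains $p^{1/p^j}$ and over which $\Sigma$ is defined. Put $n = n_E$ and $\mc{I} = \Hom(E,\overline{\Q})$. Let $I \subset \mc{I}$ be the set of the $\alpha n$ embeddings that induce primes in $\Sigma_E$. Then $u_E(\Sigma)$ is the rank of the pairing of $A = \Q^I$ with $U = \mc{O}_E^{\times} \otimes \Q$ given by
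$$
(x,u) \mapsto \log_p u^x, \qquad u^x = \prod_{\tau} \tau(u)^{x_{\tau}}.
$$

Let $A' \subseteq A$, and let $N \subseteq \Q^{\mc{I}}$ be the span of its conjugates under $\Gal(\overline{\Q}/\Q)$. A unit with $p$-adic logarithm zero is a root of unity. Hence $u \in A'^{\perp}$ satisfies $u^x = 1$ in $\overline{\Q}^{\times} \otimes \Q$ for all $x \in A'$, and so for all $x \in N$. The vector $(\log|\tau u|)_{\tau}$ is then orthogonal to $N$ in $\R^{\mc{I}}$. Dirichlet's unit theorem gives
\begin{equation} \label{dirichlet}
l(A') \ge \dim N^{\iota=1}-1 = \tfrac12\bigl(\dim N+{\rm tr}(\iota \mid N)\bigr)-1.
\end{equation}

Let $\Pi$ be the orthogonal projection of $\R^{\mc{I}}$ onto $N \otimes \R$. It commutes with a transitive group of permutations of $\mc{I}$, so its diagonal entries all equal $(\dim N)/n$. The diagonal entries of the projection onto $A' \otimes \R$ are no larger, and they vanish outside $I$. Taking traces, we obtain
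\begin{equation} \label{spread}
\dim A' \le \alpha\dim N.
\end{equation}

It remains to bound the trace in \eqref{dirichlet}. Let $\bar{\iota}$ be the average of the permutation matrices of the conjugates of $\iota$. Let $C_j$ be the Galois group of $\Q(\mu_{p^j},p^{1/p^j})$ over $\Q(\mu_{p^j})$. This group is cyclic, its order tends to infinity with $j$, and it acts freely on the $p^j$th roots of $p$. For a conjugate $\iota'$ of $\iota$ and $\sigma \in C_j$, we have $\sigma\iota'\sigma^{-1} = \sigma^2\iota'$ on these roots. For at most two values of $\sigma$ does this element carry one given root to another given root. Therefore every entry of $\bar{\iota}$ is at most $2/|C_j|$. The entries are nonnegative with sum $n$, so the sum of their squares is at most $2n/|C_j|$. By the Cauchy--Schwarz inequality,
$$
|{\rm tr}(\iota \mid N)| = |{\rm tr}(\bar{\iota}\,\Pi)| \le \epsilon_jn, \qquad \epsilon_j = (2/|C_j|)^{1/2}.
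$$

By \eqref{dirichlet} and \eqref{spread}, Corollary \ref{slopes} applies with $\theta = 1/(2\alpha)$ and $\eta = \epsilon_jn/2+1$. It gives
$$
u_E(\Sigma) \ge \frac{\alpha}{1+2\alpha}\,(n-\epsilon_jn-2).
$$
Since $\Omega$ contains all $p$-power roots of $p$, we may let $j$ tend to infinity.
\end{proof}

\section{Ranks of cup product pairings} \label{ranks}

For $E \subseteq E'$, the dual of corestriction embeds $W_E$ in $W_{E'}$, and we regard this as an inclusion. If $E'/E$ is Galois, then \eqref{descent} gives
\begin{equation} \label{invariants}
W_{E'}^{\Gal(E'/E)} = W_E.
\end{equation}
For $\phi \in W_E$, let $\rk_E(\phi)$ be the rank of the form $\phi(a \cup b)$ on $H^1(E) \otimes \fpb$.

A function $f \colon \mc{S} \to \fpb$ that factors through $S_E$ defines the element $\sum_{v \in S_E} f(v)\inv_v$ of $W_E$, which we also denote by $f$. This is compatible with enlarging $E$, and the element is zero exactly when the function is constant. If $H$ is the class field of $Y_E$, the norm $Y_H \to Y_E$ is zero. By (B), every element of $W_E$ is therefore given in $W_H$ by a function on $S_H$.

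By (C), $\rk_E(f)$ is the codimension in $\mc{L}_E \otimes \fpb$ of the space of those $x$ for which $fx$ again lies in $\mc{L}_E \otimes \fpb$. It follows that
\begin{equation} \label{product}
\rk_E(ff') \le \rk_E(f)+\rk_E(f').
\end{equation}
Suppose that $f$ takes $s$ values. The characteristic function $1_{\Theta}$ of a level set $\Theta$ of $f$ is a product of fewer than $s$ functions of the form $af+b$, so
\begin{equation} \label{level}
\rk_E(1_{\Theta}) \le s\rk_E(f).
\end{equation}

We thus begin with characteristic functions. Let $\Sigma$ be a block of density $\alpha$ with complement $T$. Let $D$ be the space of locally constant functions $T \to \fp$ modulo constants. For a subfield $L$ of $\Omega$ containing a layer over which $\Sigma$ is defined, let $D_L$ be the space of $\Gal(\Omega/L)$-invariants in $D$. For a layer $E$ of this kind, put $y_E = \dim D_E$. Shapiro's lemma gives an exact sequence
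\begin{equation} \label{Dseq}
0 \to \fp^{T_E}/\fp \to D_E \to H^1(E) \to \bigoplus_{v \in T_E} H^1(E_v,\fp).
\end{equation}

\begin{lemma} \label{formula}
If $\Sigma$ is defined over $E$, then
$$
\rk_E(1_{\Sigma}) = \rk_E(1_T) = \alpha n_E+2w_E-2y_E.
$$
The limit $\rho(\Sigma) = \lim_E \rk_E(1_{\Sigma})/n_E$ exists and equals $\alpha-2\inf_E y_E/n_E$.
\end{lemma}

\begin{proof}
The first equality holds because $1_{\Sigma} = -1_T$ in $W_E$. Put $\mc{H} = \bigoplus_{v \in \Sigma_E} H^1(E_v,\fp)$, a space of dimension $\alpha n_E+2|\Sigma_E|$. By (C), the orthogonal complement in $\mc{H}$ of the projection of $\mc{L}_E$ is $\mc{L}_E \cap \mc{H}$, and this lies in the projection. Hence
$$
\rk_E(1_{\Sigma}) = \dim\mc{H}-2\dim(\mc{L}_E \cap \mc{H}).
$$
By \eqref{Dseq} and (C), we have $\dim(\mc{L}_E \cap \mc{H}) = y_E-(|T_E|-1)-\dim Y_E/p$. This gives the formula.

For a finite $p$-group $P$, the dimension of an $\fp[P]$-module is at most $|P|$ times that of its invariants. Thus $y_E/n_E$ does not increase when $E$ is enlarged. The last assertion now follows from Proposition \ref{sublinear}.
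\end{proof}

\begin{proposition} \label{positive}
For a block $\Sigma$ of density $\alpha$, we have
$$
\rho(\Sigma) \ge \frac{\alpha(1-2\alpha)}{1+2\alpha}.
$$
\end{proposition}

\begin{proof}
Let $\Sigma$ be defined over $E$. Choose a decomposition group in $G_E$ for each $v \in T_E$, and let $\mc{D}$ be the closed subgroup that these generate. Let $m$ be the rank of its image in $\Gamma_E$, which is positive because of the cyclotomic $\zp$-extension. The maximal abelian pro-$p$ extension of $E$ unramified outside $\Sigma_E$ has Galois group of rank $\alpha n_E-u_E(\Sigma)$, so this number is at least $d_E-m$. With $N = \dim H^1(E)$, we get
\begin{equation} \label{corank}
N-m \le \alpha n_E-u_E(\Sigma)+w_E.
\end{equation}

Choose a surjection $G_E \to \zp^m$ that maps $\mc{D}$ onto a subgroup $\bigoplus_k q_k\zp{\bf e}_k$. For a $G_E$-module $B$, let $Z(B)$ be the space of crossed homomorphisms $G_E \to B$ that vanish on $\mc{D}$. Write $G_E$ as a quotient of a free pro-$p$ group of rank $N$, and apply Lemma \ref{fox} with the $r_k$ lifting elements of $\mc{D}$. For large $j$, we obtain $\dim Z(B_j) \le (N-m+1)j$. Let $P = \Gal(E'/E)$ be a finite quotient through which $G_E$ acts on $B_j$. By \eqref{average},
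$$
\dim Z(\fp[P]) \le (N-m+1)|P|.
$$

Under the isomorphism $H^1(E') \cong H^1(G_E,\fp[P])$, a class that vanishes at all primes in $T_{E'}$ is represented by a crossed homomorphism that is principal on each chosen decomposition group. Such crossed homomorphisms form a space of dimension at most $\dim Z(\fp[P])+g_E|P|$. Moreover, $|T_{E'}| \le g_E|P|$ and $g_E \le w_E+1$. Using \eqref{Dseq} and \eqref{corank}, we find that
$$
\frac{y_{E'}}{n_{E'}} \le \frac{N-m+1+2g_E}{n_E} \le \alpha-\frac{u_E(\Sigma)}{n_E}+\frac{3w_E+3}{n_E}.
$$
Now let $E$ grow. Propositions \ref{sublinear} and \ref{units} give $\inf_E y_E/n_E \le 2\alpha^2/(1+2\alpha)$, and Lemma \ref{formula} completes the proof.
\end{proof}

Call a block $\Sigma$ \emph{exceptional} if $\rho(\Sigma) = 0$. Its complement is then exceptional too, so both have density $1/2$ by Proposition \ref{positive}. By \eqref{product}, the intersection of two exceptional blocks is empty or exceptional. Comparing densities, we see that any two exceptional blocks are equal or complementary. Their characteristic functions therefore span a subspace $W^0$ of $\bigcup_E W_E$ of dimension at most $1$.

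\begin{corollary} \label{uniform}
For each layer $F_1$, there is an $\epsilon > 0$ such that, for all sufficiently large layers $E$, every $\phi \in W_{F_1}$ outside $W^0$ satisfies $\rk_E(\phi) \ge \epsilon n_E$.
\end{corollary}

\begin{proof}
Let $H$ be the class field of $Y_{F_1}$, and represent $\phi$ by a function on $S_H$. Since $\phi \notin W^0$, one of its level sets is a block $\Theta$ with $\rho(\Theta) > 0$. By \eqref{level}, we have $\rk_E(\phi) \ge \rk_E(1_{\Theta})/g_H$. Only finitely many blocks are defined over $H$, so the result follows.
\end{proof}

Our remaining task is to show that $W^0 = 0$. We first need a thin $\zp$-extension of some layer. For abelian $F$, the cyclotomic one will do \cite{fw}. In general, we use the next lemma, which will also be the key step in Section \ref{multiple}. Its fixed point comes from a special case of a result of Koll\'ar and Szab\'o \cite[Proposition A.2]{ry}, for which we include a direct argument.

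\begin{lemma} \label{fixed}
Let $P$ be a finite $p$-group. Let $V$, $W$, and $Z$ be finite-dimensional $\fpb[P]$-modules, and let $\beta \colon V \times W \to Z$ be bilinear and $P$-equivariant. Let $e$ be the minimum over $a \in V$ of the dimension of the kernel of $\beta(a,\,\cdot\,)$. Then $W$ has a $P$-stable subspace $W'$ of dimension $e$ such that
$$
\dim\beta(V,\phi) \le \dim W-e \quad \text{for all } \phi \in W'.
$$
\end{lemma}

\begin{proof}
We may assume that $e > 0$. The subspaces of dimension $e$ all of whose elements satisfy the inequality form a closed subset $\mc{C}$ of the Grassmannian, and hence of ${\bf P}(\bigwedge^e W)$.

Suppose that $K_a = \ker\beta(a,\,\cdot\,)$ has dimension $e$, as it does for $a$ in a dense open set. For $\phi \in K_a$ and $a' \in V$, we have $\beta(a',\phi) \in \beta(a,W)$. Otherwise $\beta(a+sa',\,\cdot\,)$ would have larger rank than $\beta(a,\,\cdot\,)$ for all but finitely many scalars $s$. Thus $K_a \in \mc{C}$.

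Let $\mc{O}$ be the ring of polynomial functions on $V$. Choose $\omega \in \mc{O} \otimes \bigwedge^e W$, with coordinates having no common factor, such that $\omega(a)$ spans $\bigwedge^e K_a$ for general $a$. This determines $\omega$ up to a constant. Since $P$ has no nontrivial character with values in $\fpb^{\times}$, it fixes $\omega$.

Choose linear coordinates $x_1, \ldots, x_n$ on $V$ such that $\sigma x_i-x_i$ lies in the span of $x_1, \ldots, x_{i-1}$ for all $\sigma \in P$. Order the monomials lexicographically with $x_1 < \cdots < x_n$. Each $\sigma$ sends a monomial to itself plus a combination of smaller ones. Hence $P$ fixes the coefficient $\omega_0 \in \bigwedge^e W$ of the largest monomial $\xi$ in $\omega$. If $h$ is a homogeneous polynomial of degree $k$ vanishing on $\mc{C}$, then $h(\omega) = 0$, and $h(\omega_0)$ is the coefficient of $\xi^k$ in $h(\omega)$. So $\omega_0$ defines a point of $\mc{C}$, and we take this point as $W'$.
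\end{proof}

\begin{proposition} \label{onethin}
Some layer has a thin $\zp$-extension.
\end{proposition}

\begin{proof}
Let $F_1$ be the maximal elementary abelian extension of $F$ in $\Omega$. By Corollary \ref{uniform} and Proposition \ref{sublinear}, every sufficiently large layer $E \supseteq F_1$ satisfies $\rk_E(\phi) > 2w_E$ for all $\phi \in W_{F_1}$ outside $W^0$. Suppose that such an $E$ is Galois over $F$, with group $P$. Apply Lemma \ref{fixed} to
$$
(V_E \otimes \fpb) \times W_E \to \Hom(H^1(E),\fpb), \qquad (a,\phi) \mapsto \phi(a \cup \,\cdot\,).
$$
Since $V_E$ has codimension at most $w_E$ in $H^1(E)$, each $\phi \in W'$ has $\rk_E(\phi) \le 2w_E$. If $e \ge 2$, then $W'$ contains a $P$-stable plane. The group $P$ acts on this plane by unitriangular matrices, hence through an elementary abelian quotient. By \eqref{invariants}, the plane lies in $W_{F_1}$, and therefore in $W^0$. This is impossible, so $e \le 1$. By Lemma \ref{firstorder}b, the module $M_{\tilde{E}}$ has rank at most $1$ over $R = \fp[[\Gamma_E]]$.

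We now take $E$ to be the extension of degree $p$ in the cyclotomic $\zp$-extension $K$ of a sufficiently large Galois layer $E_0$, and we show that the rank is not $1$. Let $\sigma \in \Gal(\tilde{E}/E_0)$ lift a generator of $\Gal(K/E_0)$. Put $\gamma = \sigma^p$ and $N = \Gal(\tilde{E}/K)$, so that $\Gamma_E = \gamma^{\zp} \times N$. Conjugation by $\sigma$ fixes $\gamma$ and preserves $N$, and $\sigma$ acts semilinearly on $M_{\tilde{E}}$. Suppose that the rank is $1$. Then $\sigma$ multiplies a basis vector over the fraction field of $R$ by some element $u$, and
$$
\gamma = u\,\sigma(u)\cdots\sigma^{p-1}(u).
$$

Put $t = \gamma-1$. The graded ring of $R$ for the ideal generated by the augmentation ideal of $N$ is a polynomial ring over $\fp[[t]]$ on a basis of $N/N^p$. Choose this basis so that $\sigma$ is unitriangular, and order the monomials as in the proof of Lemma \ref{fixed}. For nonzero $x \in R$, let $\lambda(x) \in \fp[[t]]$ be the coefficient of the largest monomial in the initial form of $x$. The map $\lambda$ is multiplicative and $\sigma$-invariant, and it extends to the fraction field. We obtain $1+t = \lambda(u)^p$ in $\fp((t))$, which is false. Hence $M_{\tilde{E}}$ is torsion, and Lemma \ref{parameters} applies with $c = 1$.
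\end{proof}

\begin{proposition} \label{noexceptional}
There are no exceptional blocks.
\end{proposition}

\begin{proof}
Suppose that $\Sigma$ is exceptional, with complement $T$. We will construct an exceptional block properly contained in $T$, which is impossible. By Lemma \ref{formula}, every layer $E$ over which $\Sigma$ is defined satisfies
\begin{equation} \label{tight}
n_E/4 \le y_E \le n_E/4+w_E \qquad \text{and} \qquad \rk_E(1_T) \le 2w_E.
\end{equation}
By Proposition \ref{onethin}, we may fix such an $E$ with a thin $\zp$-extension $K = \bigcup_n E_n$. Let $\Gamma = \Gal(K/E)$. The group $D_K$ is infinite by \eqref{tight}, and its $\Gamma$-invariants are finite. Its Pontryagin dual is thus a finitely generated $\fp[[\Gamma]]$-module of positive rank. Choose a nonzero element $\bar{f}$ of the maximal $\fp[[\Gamma]]$-divisible submodule of $D_K$. It lies in every submodule of finite index.

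We first show that $\bar{f}$ is a universal norm. Let $E'$ be a layer Galois over $E$, and put $P = \Gal(E'K/K)$. For large $n$, we have $P = \Gal(E'E_n/E_n)$. The injective hull of the $\fp[P]$-module $D_{E'E_n}$ is free of rank $y_{E_n}$, and by \eqref{tight} the module has codimension at most $|P|w_{E_n}$ in it. The norm maps the hull onto its invariants, which are $D_{E_n}$. So the norm of $D_{E'E_n}$ has codimension at most $|P|w_{E_n}$ in $D_{E_n}$. As $K$ is thin, the norm of $D_{E'K}$ is a $\Gamma$-submodule of finite index in $D_K$, and it contains $\bar{f}$. The norm element of a group is a right multiple of the norm element of any subgroup. We conclude that
\begin{equation} \label{universal}
\bar{f} \in N_{K''/K'}D_{K''}
\end{equation}
whenever $K' \subseteq K''$ are finite extensions of $K$ in $\Omega$ with $K''/K'$ Galois.

Lift $\bar{f}$ to a nonconstant function $f \colon T \to \fp$, and extend $f$ by zero to $\mc{S}$. Now let $E' \supseteq E$ be any layer such that $f$ factors through $S_{E'}$. Put $E'_n = E'E_n$, $K' = E'K$, and $G = \Gal(\Omega/K')$. We claim that for each $b \in H^1(G,\fp)$, there is a $b' \in H^1(G,\fp)$ that agrees with $f(x)b$ on the decomposition group of $x$, for every $x \in T$.

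We may assume that $b \neq 0$. Let $K''$ be the extension of $K'$ cut out by $b$, and choose $\sigma \in \Gal(K''/K')$ with $b(\sigma) = 1$. By \eqref{universal}, $\bar{f}$ is the norm of some $\psi \in D_{K''}$. The element $\bar{h} = -\sum_{i=0}^{p-1} i\sigma^i\psi$ satisfies $(\sigma-1)\bar{h} = \bar{f}$. Lift it to a function $h$ on $T$. For $\tau \in G$, we then have
$$
\tau h-h = b(\tau)f-b'(\tau)
$$
on $T$, for a constant $b'(\tau) \in \fp$. Both $\tau \mapsto \tau h-h$ and $\tau \mapsto b(\tau)f$ are crossed homomorphisms, so $b'$ is a homomorphism. If $\tau$ fixes $x$, evaluation at $x$ gives $b'(\tau) = f(x)b(\tau)$. This proves the claim.

Fix $n$, and apply the claim to the restrictions of a basis of $H^1(E'_n)$. The resulting classes and their local identities descend to $E'_m$ for some $m \ge n$. We obtain a linear map $b \mapsto b'$ from $H^1(E'_n)$ to $H^1(E'_m)$ such that $b'$ and $f(v)\res b$ have the same localization at each $v \in T_{E'_m}$. For $u \in H^1(E'_m)$, the projection formula gives
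$$
\sum_{v \in S_{E'_n}} f(v)\inv_v(b \cup \cores u) = \sum_{v \in T_{E'_m}} \inv_v(b' \cup u).
$$
The augmentation ideal $I$ of $\fp[\Gal(E'_m/E'_n)]$ is a quotient of that group ring, as the group is cyclic. The cokernel of corestriction on $H^1$ embeds in $H^2(G_{E'_n},I)$, so by (A) it has dimension at most $w_{E'_m}$. Together with \eqref{tight}, this yields
$$
\rk_{E'_n}(f) \le \rk_{E'_m}(1_T)+w_{E'_m} \le 3w_{E'_m}.
$$
Since $K'$ is thin, $\rk_{E'_n}(f)$ is bounded in $n$.

Thus $\rk_{E''}(f)/n_{E''}$ takes arbitrarily small values on arbitrarily large layers $E''$. Let $\Theta$ be the level set of a nonzero value of $f$. It is a block properly contained in $T$, and $\rho(\Theta) = 0$ by \eqref{level}. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cup}]
We now know that $W^0 = 0$. The assertion for invariant $\phi$ follows from \eqref{invariants} and Corollary \ref{uniform} with $F_1 = F$. For any nonzero $\phi \in W_E$, the span of its conjugates under the $p$-group $\Gal(E/F)$ contains a nonzero invariant $\phi_0$. This is a linear combination of at most $w_E$ conjugates of $\phi$, all of the same rank. Hence $w_E\rk_E(\phi) \ge \rk_E(\phi_0) \ge \epsilon n_E$.
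\end{proof}

\section{Heights over multiple $\zp$-extensions} \label{multiple}

The following criterion involves only the linear forms that come from the base field.

\begin{proposition} \label{criterion}
Let $E$ be a layer that is Galois over $F$, and let $1 \le c \le n_E/2$. Suppose that $\rk_E(\phi) \ge (c+1)w_E$ for every nonzero $\phi \in W_F$. Then $E$ has a thin $\zp^c$-extension, and $\hgt(E') \ge c$ for every layer $E' \supseteq E$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{fixed} with $P = \Gal(E/F)$, $V = (V_E \otimes \fpb)^c$, $W = W_E^c$, and
$$
\beta\bigl((a_i),(\phi_i)\bigr) = \sum_{i=1}^c \phi_i(a_i \cup \,\cdot\,) \in \Hom(H^1(E),\fpb).
$$
Suppose that $e > 0$. Then $W'$ contains a nonzero $P$-invariant element $(\phi_i)$, and each $\phi_i$ lies in $W_F$ by \eqref{invariants}. The map $a \mapsto \phi_i(a \cup \,\cdot\,)$ has rank less than $cw_E$ on $V_E \otimes \fpb$, so $\rk_E(\phi_i) < (c+1)w_E$. The hypothesis then forces every $\phi_i$ to vanish, a contradiction.

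Thus $e = 0$. A general tuple $(a_i)$ attains this minimum, and it is linearly independent because $c \le d_E$. We conclude by Lemma \ref{firstorder}a and Proposition \ref{thinheight}b.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\epsilon \le 1/2$ as in Theorem \ref{cup}, and put
$$
c_E = \Bigl\lfloor \frac{\epsilon n_E}{w_E+1} \Bigr\rfloor-1.
$$
By Proposition \ref{sublinear}, $c_E$ tends to infinity. For a sufficiently large Galois layer $E$, Theorem \ref{cup} and Proposition \ref{criterion} give
\begin{equation} \label{final}
\hgt(E') \ge c_E \ge \frac{\epsilon}{2}\cdot\frac{n_E}{w_E+1} \quad \text{for all layers } E' \supseteq E.
\end{equation}
This proves the theorem, with $\delta = \epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclotomic}]
By the theorem of Ferrero and Washington \cite{fw}, the $p$-ranks of the class groups of the fields $F(\mu_{p^n})$ are bounded. So are their numbers of primes above $p$, and hence $F(\mu_{p^{\infty}})$ is thin. Fix a Galois layer $E_0$ such that \eqref{final} holds for all Galois layers containing it. Then $E_0(\mu_{p^{\infty}})$ is thin, so $w_{E_0(\mu_{p^n})}$ is bounded. For any layer $E \supseteq E_0$, apply \eqref{final} to the extension $E(\mu_{p^n})/E_0(\mu_{p^n})$, whose degree is at most $[E:E_0]$.
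\end{proof}

This proof applies to any $F$ whose cyclotomic $\mu$-invariant vanishes. Note also that Propositions \ref{criterion} and \ref{thinheight}a bound $X_{L'}$ for noncommutative $p$-adic Lie extensions $L' \subseteq \Omega$ containing the thin $\zp^c$-extension: the module is finitely generated over the Iwasawa algebra of a normal subgroup of codimension $c$.

For the primes treated in \cite{sharifi}, no enlargement of the base is needed.

\begin{corollary}
For odd $p < 1000$ and $n \ge 1$, we have $\hgt(\Q(\mu_{p^{n+1}})) \ge \lfloor p^n/3 \rfloor-1$.
\end{corollary}

\begin{proof}
Put $F = \Q(\mu_p)$ and $E = \Q(\mu_{p^{n+1}})$. As recalled in \cite[Sections 4 and 5]{sharifi}, the group $X_{\Q(\mu_{p^{\infty}})}$ is generated over $\zp$ by at most $3$ elements. Hence $w_E \le 3$.

Let $\phi \in W_F$ be nonzero. By \cite[Theorem 3.2]{sharifi}, the cup products of $p$ with cyclotomic $p$-units span $H^2(F)$, so $\phi(p \cup u) \neq 0$ for one such $u$. Both $p$ and $u$ are norms of $p$-units of $E$, say $a$ and $b$. If $\sigma$ generates $\Gal(E/F)$, the restriction of $p$ to $H^1(E)$ is $(\sigma-1)^{p^n-1}a$, and it pairs nontrivially with $b$ under $\phi$. The map $x \mapsto \phi(x \cup \,\cdot\,)$ commutes with $\sigma$, so its image contains a free $\fp[\Gal(E/F)]$-module, and likewise after extension of scalars. Thus $\rk_E(\phi) \ge p^n$, and Proposition \ref{criterion} applies.
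\end{proof}

\section{Free pro-$p$ extensions}

We finish with the proof of Theorem \ref{free}. The first step is to find suitable characters.

\begin{lemma} \label{characters}
For every $c \ge 1$, there are a layer $E$ and a surjection $(a_1,\ldots,a_c) \colon G_E \to \zp^c$ such that $a_i \cup a_j = 0$ in $H^2(G_E,\zp)$ for all $i$ and $j$, and such that the map
\begin{equation} \label{onto}
H^1(G_E,\zp(k)) \to H^2(G_E,\zp(k))^c, \qquad b \mapsto (a_i \cup b)_i,
\end{equation}
is surjective for $k = 0$ and $k = 1$.
\end{lemma}

\begin{proof}
Replacing $F$ by a layer does not change $\Omega$. By Proposition \ref{onethin}, we may thus assume that $F$ has a thin $\zp$-extension. The composita of its finite subextensions with one sufficiently large Galois layer are Galois over $F$, with $w_E$ bounded and $n_E$ unbounded. By Theorem \ref{cup}, we can therefore choose $E$ so that, with $w = w_E$ and $c' = c(w+1)$, we have $d_E \ge c'$ and
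$$
\rk_E(\phi) \ge (c'+3)w \quad \text{for all nonzero } \phi \in W_E.
$$

Let $U$ be the intersection of the images of $H^1(G_E,\zp)$ and $H^1(G_E,\zp(1))$ in $H^1(E)$. Each image has codimension at most $w$. For a nonzero $(\phi_i) \in \Hom(H^2(E),\fp)^{c'}$, consider the tuples $(\bar{a}_i) \in V_E^{c'}$ such that $\sum_i \phi_i(\bar{a}_i \cup \,\cdot\,)$ vanishes on $U$. They form a subspace of codimension at least $(c'+3)w-3w = c'w$. There are fewer than $p^{c'w}$ such subspaces, so some tuple lies in none of them. For this tuple, the map $U \to H^2(E)^{c'}$ given by the cup products is surjective. If $w > 0$, this forces the $\bar{a}_i$ to be linearly independent. If $w = 0$, we choose them so.

Lift the $\bar{a}_i$ to a basis of a direct summand $A$ of $\Hom(G_E,\zp)$. The cup product on $A$ is alternating, and $H^2(G_E,\zp)$ is a quotient of $\zp^w$. We may therefore lift the cup product to an alternating map $A \times A \to \zp^w$. An isotropic direct summand of rank $j < c$ has an orthogonal complement that is a direct summand of rank at least $c'-jw > j$, so it can be enlarged. Hence $A$ has an isotropic direct summand of rank $c$. Let $a_1, \ldots, a_c$ be a basis of it. The maps \eqref{onto} are then surjective modulo $p$, and so they are surjective.
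\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Take $E$ and the $a_i$ as in Lemma \ref{characters}. Let $\mc{F}$ be the free pro-$p$ group on $x_1, \ldots, x_c$, with closed descending central series $\mc{F} = \mc{F}_1 \supseteq \mc{F}_2 \supseteq \cdots$. The quotients ${\rm gr}_j = \mc{F}_j/\mc{F}_{j+1}$ are free $\zp$-modules of finite rank. The $a_i$ define a surjection $G_E \to {\rm gr}_1$. It lifts to $\mc{F}/\mc{F}_3$, because the components of the obstruction are combinations of the classes $a_i \cup a_j$.

Suppose that we have a lift $\pi \colon G_E \to \mc{F}/\mc{F}_{j+1}$ for some $j \ge 2$. The obstruction to lifting $\pi$ to $\mc{F}/\mc{F}_{j+2}$ lies in $H^2(G_E,\zp) \otimes {\rm gr}_{j+1}$. For $b \in \Hom(G_E,\zp)$ and $y \in {\rm gr}_j$, multiplying $\pi$ by the central homomorphism $\tau \mapsto y^{b(\tau)}$ changes the obstruction by
$$
\pm\sum_{i=1}^c (a_i \cup b) \otimes [x_i,y].
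$$
The commutators $[x_i,y]$ span ${\rm gr}_{j+1}$. By \eqref{onto} for $k = 0$, finitely many such changes make the obstruction vanish, and they do not alter $\pi$ modulo $\mc{F}_j$. In the limit, we obtain a homomorphism $G_E \to \mc{F}$ that is surjective on the abelianization, hence surjective. Let $L$ be the fixed field of its kernel.

Let $E'$ be a finite Galois extension of $E$ in $L$, with group $P$. Let $I$ be the augmentation ideal of $\zp[P]$, and put $M = H^2(G_{E'},\zp(1))$. As in the proof of Lemma \ref{firstorder}, $IM/I^2M$ is the cokernel of the map
$$
H^1(G_E,\zp(1)) \to H^2(G_E,\zp(1)) \otimes P^{\rm ab}
$$
given by cup product with $G_E \to P^{\rm ab}$. This character factors through the surjection $\zp^c \to P^{\rm ab}$, so the cokernel vanishes by \eqref{onto} for $k = 1$. Nakayama's lemma gives $IM = 0$. Corestriction is therefore an isomorphism from $M$ to $H^2(G_E,\zp(1))$. Since all corestriction maps on $H^2$ are surjective, the same holds when $E' \subseteq L$ is not Galois over $E$.

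Finally, we apply (B). Comparing ranks gives $g_{E'} = g_E$, and comparing torsion subgroups shows that the norm $Y_{E'} \to Y_E$ is an isomorphism.
\end{proof}

In particular, the maximal abelian subextension of $L/E$ is a $\zp^c$-extension $L'$ for which $Y_{L'}$ is finite and $X_{L'}$ is finitely generated over $\zp$.

\end{document}
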